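\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Ql}{\overline{\mathbf Q}_\ell}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\PP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\DM}{\mathbf{DM}}
\newcommand{\Chow}{\mathbf{Chow}}
\newcommand{\Rep}{\mathbf{Rep}(\hat G)}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
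\newcommand{\Id}{\mathrm{Id}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sF}{\mathscr F}
\newcommand{\sU}{\mathscr U}
\newcommand{\flip}{\mathsf P}
\newcommand{\ra}{\rightarrow}

\title[Exceptional Chow motives]{Exceptional Chow motives via the integral identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass{14C15, 14F42, 14D24}
\keywords{Nearby motivic sheaves, finite-dimensional motives, motivic Galois groups}

\begin{abstract}
We lift Yun's Galois representations of type $G_2$ and $E_8$ to symmetric monoidal functors from the representations of these groups to Chow motives, over any field of characteristic zero. This answers Serre's question on exceptional motivic Galois groups in terms of algebraic cycles, with all tensor identities holding modulo rational equivalence. In particular the Kimura--O'Sullivan conjecture holds for these motives, which in general are not of abelian type. The proof uses the categorified integral identity, the nilpotent part of the monodromy of nearby motivic sheaves, and a criterion of finite-dimensionality for monoidal functors that are not known to be symmetric.
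\end{abstract}
\maketitle

\section{Introduction}

Let $\hat G$ be the split simple group of type $G_2$ or $E_8$ over $\Q$. For every field $k$ of characteristic zero and every $x\in k\setminus\{0,1\}$ we construct a symmetric monoidal functor
\[M_x:\Rep\ra\Chow(k)\]
with values in Chow motives with rational coefficients. For $k=\Q$ and $x$ outside a thin set, it is fully faithful modulo homological or numerical equivalence. Thus there is a Lie algebra of type $E_8$ in $\Chow(\Q)$ whose $249$th exterior power vanishes, whose tensor powers satisfy the Tate conjecture, and whose motivic Galois group in the sense of Grothendieck is $E_8$.

Serre asked in \cite[8.8]{Serre} whether $G_2$ or $E_8$ is the Galois group of a motive. Dettweiler and Reiter \cite{DR} treated $G_2$, and Yun \cite{Yun} treated $G_2$, $E_7$ and $E_8$ by the method of rigid Hecke eigensheaves of Heinloth--Ng\^o--Yun \cite{HNY}. See also \cite{Patrikis,Faergeman}. In these works the Galois group is defined by an $\ell$-adic realization or by Andr\'e's motivated cycles, and the question of rational equivalence is not addressed.

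A functor such as $M_x$ can exist only if the motives involved are finite-dimensional in the sense of Kimura \cite{Kimura} and O'Sullivan. This property is conjectured for all Chow motives. Kimura's proof covers the tensor category generated by curves, and the conjecture is open even for cubic fourfolds (see \cite{MRS} for a recent account). Motives with exceptional Galois group lie outside that category. Their finite-dimensionality is the main point of the present work.

With the motivic Satake equivalence of Richarz--Scholbach \cite{RS}, Yun's construction gives a monoidal functor $E$ from $\Rep$ to motives on $X=\PP^1\setminus\{0,1,\infty\}$. The difficulty is that $E$ has no formal reason to be symmetric. Hecke operators at two points $y$ and $x$ commute, but their commutation differs from the flip by an automorphism $R$ of $E_y(V)\otimes E_x(W)$. In cohomology $R$ is the identity by Schur's lemma. To draw a conclusion in the Chow group from this, one would need the nilpotence conjecture.

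We let instead $y$ tend to $1$. Ivorra showed in \cite{Ivorra} that the integral identity of Kontsevich and Soibelman is the commutation of Ayoub's nearby motivic sheaves with Braden's hyperbolic localization; see \cite{Pham} for general $\Gm$-actions. He also stressed that nearby motives, unlike virtual ones, retain the nilpotent part of the monodromy. We use both facts. The first shows that the limit of $E_y(V)$ is a mixed Tate motive. The second forces the limit of $R$ into the centralizer of a regular nilpotent element. Now a closed diagram built from $R$ does not depend on $y$, so it can be computed in the limit, where it is a scalar. An argument of invariant theory deduces finite-dimensionality from this.

\par\smallskip{\itshape Content of this work}\par\smallskip

Section~\ref{sec:hecke} recalls the results of Richarz--Scholbach and of Yun, and constructs $E$ and $R$. Section~\ref{sec:main} states and proves the main result, Theorem~\ref{theo:main}. Section~\ref{sec:appl} applies it to motivic Galois groups and to the Tate and Hodge conjectures. The criterion of finite-dimensionality is proved in Appendix~\ref{app:A}, and the application of the integral identity is in Appendix~\ref{app:B}.

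\par\smallskip{\itshape Notation and convention}\par\smallskip

We write $\Rep$ for the finite-dimensional representations of $\hat G$ over $\Q$, and $c$ for its symmetry. The symmetry of any other tensor category is denoted by $\flip$. A monoidal functor is strong and $\Q$-linear, but not necessarily symmetric. The dual group $G$ of $\hat G$ is isomorphic to $\hat G$; it is both adjoint and simply connected.

We denote by $\DM(S)$ the \'etale motives on $S$ with rational coefficients, and we use the $\ell$-adic realization of \cite{AyoubEtale} with coefficients extended to $\Ql$. The operations $f^*,f_!,\otimes$ extend coherently to Artin stacks locally of finite type \cite{LZ}, \cite[Appendix A]{Khan}. We write $\Gamma_c(S,-)$ for the direct image with compact support to the base field.

Constructible motives carry the weight structure of \cite{Bondarko,Hebert}. The object $\one(a)[b]$ over a field has weight $b-2a$, the operations $f^*,f_!,\otimes$ preserve weights $\leq0$, and every morphism from weights $\leq0$ to weights $\geq1$ is zero. Over a field $k$ the heart is $\Chow(k)$. A motive over a field is \emph{Tate} if it lies in the thick subcategory generated by the $\one(a)$. Over a number field this subcategory has a $t$-structure \cite{Levine}, whose heart consists of the \emph{mixed Tate} motives. The realization is $t$-exact and conservative on it, and faithful on the heart.

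\section{Hecke operators and their motivic eigenvalues}\label{sec:hecke}

Let $\Gr=LG/L^+G$ be the affine Grassmannian of $G$ over $\Q$. Its $L^+G$-orbits have even dimension, so intersection complexes can be normalized to have weight zero. The following is the weight zero part of the main theorem of \cite{RS}.

\begin{theo}[Richarz and Scholbach]\label{theo:RS}
There is a monoidal functor $V\mapsto\IC_V$ from $\Rep$ to $L^+G$-equivariant motives on $\Gr$ with bounded support, under convolution. Its realization is the Satake functor of \cite{MV}. The motive $\IC_V$ is constant and Tate on each Iwahori orbit, and lies in the heart of the perverse $t$-structure on such motives. The induced functor $\Rep\ra\DM(\Gr)$ is fully faithful.
\end{theo}

By \cite{KL}, the realization of a stalk of $\IC_V$ is a sum of objects $\Ql(-i)[-2i]$. The stalk is therefore a successive extension of objects $\one(-i)[-2i]$, and $\IC_V$ has weights $\leq0$.

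Let $K\subset G$ be the centralizer of $\rho^\vee(-1)$, where $\rho^\vee$ is the half-sum of the positive coroots. Let $\tilde K\ra K$ be its simply connected cover, whose kernel is $\mu_2=\{1,z\}$. Yun considers the stack $\sB$ of $G$-bundles on $\PP^1_\Q$ with the following data: parahoric level structures at $0$ and $\infty$ with reductive quotient $K$, a Borel reduction at $1$, and a lift to $\tilde K$ of the $K$-torsor at $0$. It is smooth with affine stabilizers, and $z$ is a central automorphism of every object. A sheaf or a motive on $\sB$ is \emph{odd} if $z$ acts on it by $-1$. We use the following results of \cite[\S\S2--5]{Yun}.

\begin{theo}[Yun]\label{theo:Yun}
\leavevmode
\begin{enumerate}
\item[(a)] There is a point $u\in\sB(\Q)$, trivial as a bundle on $\Gm$, with finite automorphism group $\tilde A$, such that $\sU=B\tilde A$ is open in $\sB$. The group $\tilde A(\overline\Q)$ is an extraspecial $2$-group with centre $\mu_2$.
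\item[(b)] Every odd $\ell$-adic complex on $\sB$ vanishes outside $\sU$.
\item[(c)] There is a continuous homomorphism $\varrho:\pi_1(X)\ra\hat G(\Ql)$ such that the Hecke operator of $V$ acts on odd complexes by external product with the local system $V\circ\varrho$. The image of $\pi_1(X_{\overline\Q})$ is Zariski dense, and the local monodromy at $1$ is regular unipotent.
\end{enumerate}
\end{theo}

\begin{lemm}\label{lemm:clean}
Let $S$ be a stack locally of finite type over $\Q$. A motive on $\sB\times S$ which is odd in the first variable vanishes outside $\sU\times S$.
\end{lemm}

\begin{proof}
At a $\overline\Q$-point outside $\sU$, the element $z$ lies in the identity component of the stabilizer. Otherwise the residual gerbe would carry a nonzero odd sheaf, contrary to Theorem~\ref{theo:Yun}(b). This condition is constructible, so it holds at every geometric point $\beta$ outside $\sU$. Being semisimple of order two, $z$ equals $\lambda(-1)$ for a cocharacter $\lambda$ of $\Aut(\beta)$.

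Let $M$ be the fiber of our motive at a geometric point above $\beta$. The action of $\lambda$ is a morphism $\mathrm M(\Gm)\otimes M\ra M$, where $\mathrm M(\Gm)$ is the homological motive. The points $1$ and $-1$ define the same morphism $\one\ra\mathrm M(\Gm)$, because $-1$ is torsion. Hence $z$ acts on $M$ both by $1$ and by $-1$, and $M=0$. Geometric fibers are jointly conservative.
\end{proof}

Let $S$ be a smooth $\Q$-variety. The category $\DM(\sB\times\sB\times S)$ is monoidal for the composition $\circ$ of kernels, which is $\DM(S)$-bilinear. Its unit $\mathbf I$ is the direct image with compact support of $\one$ by the diagonal. For $y:S\ra X$, let $h:\Hk_y\ra\sB\times\sB\times S$ be the stack of pairs of objects with an isomorphism away from $y$. The coordinate $t-y$ gives a morphism $\inv:\Hk_y\ra L^+G\backslash\Gr$. As usual, base change and the projection formula make
\[T_y(V)=h_!\,\inv^*\IC_V\]
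a monoidal functor of $V$.

The automorphism $(z,z)$ lifts to $\Hk_y$ and is killed by $\inv$, so it acts trivially on $T_y(V)$. The odd parts of $T_y(V)$ in the two variables thus coincide, and
\[T_y(V)^\odd=\mathbf I^\odd\circ T_y(V)=T_y(V)\circ\mathbf I^\odd.\]
Hence $T_y^\odd$ is a monoidal functor to the category of kernels that are odd in both variables.

Let $\sA$ be the odd part of the group algebra of $\tilde A$, viewed as an Artin motive over $\Q$. Its unit element splits off a summand $\one$. Set $\sF=(u_!\one)^\odd\in\DM(\sB)$, so that $u^*\sF=\sA$. Let $b:\Gr\times X\ra\sB$ be the morphism that modifies $u$ at a point of $X$, and let $p:\Gr\times X\ra X$ be the projection.

\begin{prop}\label{prop:E}
There is a monoidal functor $E:\Rep\ra\DM(X)$ with monoidal isomorphisms $T_y(V)^\odd\simeq\mathbf I^\odd\otimes y^*E(V)$. One has
\begin{equation}\label{eq:formula}
\sA\otimes E(V)\simeq p_!(\IC_V\otimes b^*\sF).
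\end{equation}
The motive $E(V)$ is constructible and dualizable, and its realization is $V\circ\varrho$. For every field $k\supset\Q$ and every $x\in X(k)$, the fiber $E_x(V)$ is a Chow motive.
\end{prop}

\begin{proof}
We claim that the monoidal functor $M\mapsto\mathbf I^\odd\otimes M$ is an equivalence from $\DM(S)$ to the kernels that are odd in both variables. By Lemma~\ref{lemm:clean} these kernels are supported on $\sU\times\sU\times S$, where $\mathbf I^\odd$ is the representation $\sA$ of $\tilde A\times\tilde A$. The right adjoint is $(\sA^\vee\otimes-)^{\tilde A\times\tilde A}$. To check that the unit and counit are invertible, we may extend the base field so that $\tilde A$ is constant. The kernels in question are then the $\sA\otimes\sA^{\mathrm{op}}$-modules in $\DM(S)$. Since $\tilde A$ is extraspecial, $\sA$ is a central simple $\Q$-algebra. So $\sA\otimes\sA^{\mathrm{op}}=\End_\Q(\sA)$, and the claim is Morita equivalence.

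The claim for $S=X$ defines $E$. Restriction to $(u,u)$ and base change give \eqref{eq:formula}. Hence $E(V)$ is constructible, and $E_x(V)$ has weights $\leq0$. As $E$ is monoidal, $E(V)$ is dualizable with dual $E(V^\vee)$. The dual of $E_x(V)$ has therefore weights $\leq0$ too, and $E_x(V)$ has weight zero. The realization is given by Theorem~\ref{theo:Yun}(c).
\end{proof}

From now on we use leg notation: an operator on two factors of a tensor product is extended by the identity on the others.

\begin{prop}\label{prop:R}
There are endomorphisms $R^+_{V,W}$ and $R^-_{V,W}$ of $E(V)\boxtimes E(W)$ on $X^2$ with the following properties.
\begin{enumerate}
\item[(a)] Away from the diagonal they are inverse to each other and natural in $V$ and $W$, and they satisfy $R^+_{\one,W}=\Id$ and $R^+_{V\otimes V',W}=R^+_{V,W}R^+_{V',W}$.
\item[(b)] On the diagonal, $R^\pm_{V,W}=(\flip\circ E(c_{V,W}))^{\pm1}$.
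\item[(c)] Their realizations are the identity.
\end{enumerate}
\end{prop}

\begin{proof}
Let $y,x$ be the two projections of $X^2$. Where $y\neq x$, both $T_y(V)\circ T_x(W)$ and $T_x(W)\circ T_y(V)$ are the direct image of $\inv_y^*\IC_V\otimes\inv_x^*\IC_W$ from the stack of modifications at $\{y,x\}$. Taking odd parts gives an isomorphism
\[\gamma_{V,W}:y^*E(V)\otimes x^*E(W)\ra x^*E(W)\otimes y^*E(V)\]
away from the diagonal. It is natural. It is also compatible with convolution at $y$, that is, $\gamma_{V\otimes V',W}=(\gamma_{V,W}\otimes\Id)(\Id\otimes\gamma_{V',W})$. So $(\flip\circ\gamma)^{\pm1}$ satisfies (a).

We now extend $\gamma$. Let $\Gr^{(2)}\ra X^2$ be the Beilinson--Drinfeld Grassmannian of modifications of $u$ at $\{y,x\}$. Let $Q$ and $Q'$ be the direct images on $\Gr^{(2)}$ of the twisted products of $\IC_V$ and $\IC_W$ on the two convolution Grassmannians. They are canonically isomorphic away from the diagonal. Their restrictions along $i:\Gr\times X\hookrightarrow\Gr^{(2)}$ are the pullbacks of $\IC_{V\otimes W}$ and $\IC_{W\otimes V}$. The twisted products are constant along $X^2$ locally for the smooth topology, and the convolution maps are proper. Hence $i^!Q'\simeq i^*Q'(-1)[-2]$. The obstruction to extending the isomorphism to a morphism $Q\ra Q'$ thus lies in $\Hom(i^*Q,i^*Q'(-1)[-1])$.

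For motives $A,B$ on $\Gr$ one has
\[\Hom_{\Gr\times X}(A,B)=\Hom_\Gr(A,B)\oplus\Hom_\Gr(A,B(-1)[-1])^{\oplus2}.\]
There are no negative extensions in the perverse heart, so the obstruction vanishes. By the same formula and Theorem~\ref{theo:RS}, an extension restricts on the diagonal to the image of a morphism $V\otimes W\ra W\otimes V$ of $\Rep$. Its realization is the commutativity constraint defined by fusion in \cite{MV}, with no sign since the orbits have even dimension. So this morphism is $c_{V,W}$.

Tensor with the pullback of $\sF$ and push forward to $X^2$. We get an extension of $\Id_\sA\otimes\gamma$ whose restriction to the diagonal is $\Id_\sA\otimes E(c_{V,W})$. Composing with $\one\ra\sA\ra\one$ removes $\sA$. The same argument applies to $\gamma^{-1}$, and this proves (b).

For (c) we may assume $V$ and $W$ irreducible. The local system $(V\circ\varrho)\boxtimes(W\circ\varrho)$ is geometrically irreducible, so $R^+_{V,W}$ realizes to a scalar. For fixed $W$, property (a) says that these scalars define a tensor automorphism of the identity functor of $\Rep_{\Ql}$. This is an element of the centre of $\hat G$, which is trivial.
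\end{proof}

\section{Main results}\label{sec:main}

\begin{theo}\label{theo:main}
Let $k$ be a field of characteristic zero and let $x\in k\setminus\{0,1\}$.
\begin{enumerate}
\item[(1)] For every $V\in\Rep$, one has $\bigwedge^{\dim V+1}E_x(V)=0$ in $\Chow(k)$.
\item[(2)] There is a symmetric monoidal functor $M_x:\Rep\ra\Chow(k)$ such that $M_x(V)\simeq E_x(V)$ for every $V$. In particular the realization of $M_x(V)$ is the fiber of $V\circ\varrho$ at $x$.
\end{enumerate}
\end{theo}

Let $\Psi$ be Ayoub's nearby motivic sheaf functor for the function $t-1$. We use the following facts from \cite[Chapitre 3]{AyoubII} and \cite[\S\S10--11]{AyoubEtale}. The functor $\Psi$ commutes with smooth pullback and with projective direct image. On constructible motives it commutes with external products, extension of the base field and realization. In particular it is symmetric monoidal on constructible motives over a punctured neighbourhood of $1$, and it sends a constant motive to its fiber. It has a direct summand $\Upsilon$, the unipotent part, with a natural monodromy operator $N:\Upsilon\ra\Upsilon(-1)$. This operator is zero on constant motives, and it realizes to the logarithm of the unipotent monodromy.

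Fix a number field $k_0$ over which $\tilde A$ is constant.

\begin{prop}\label{prop:Tate}
Over $k_0$, the motive $\Psi E(V)$ is mixed Tate and equals $\Upsilon E(V)$.
\end{prop}

\begin{proof}
The modifications of $u$ at a point of $\Gm=X\cup\{1\}$ form Gaitsgory's degeneration $\mathscr G\ra\Gm$ \cite{Gaitsgory}. It is ind-projective, it equals $\Gr\times X$ over $X$, and its fiber at $1$ is the affine flag variety $\Fl$. The morphism $b$ extends to $\mathscr G$.

We claim that the canonical morphism
\[\Psi(\IC_V)\otimes b^*\sF\ra\Psi(\IC_V\otimes b^*\sF)\]
is invertible. Since $u\ra\sB$ is \'etale, $\mathscr G$ is \'etale over the Hecke stack. Consider the projection of the Hecke stack to $\sB\times\Gm$ given by the modified bundle. On bounded parts, and locally for the smooth topology on $\sB\times\Gm$, it is the product of $\sB$ with a copy of $\mathscr G$, and $\inv$ factors through the second factor. So $\IC_V\otimes b^*\sF$ is locally a smooth pullback of an external product with $\sF$. The claim follows. By \eqref{eq:formula} we obtain
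\begin{equation}\label{eq:limit}
\sA\otimes\Psi E(V)\simeq\Gamma_c(\Fl,\Psi(\IC_V)\otimes b^*\sF).
\end{equation}
By Proposition~\ref{prop:central}, the motive $\Psi(\IC_V)$ is constant and Tate on each Iwahori orbit $\Fl_w$.

It remains to compute $\Gamma_c(\Fl_w,b^*\sF)$. Let $s$ be a simple affine reflection, and let $\pi_s:\sB\ra\sB^s$ be the $\PP^1$-bundle that weakens the level structure at $1$ to the parahoric of $s$. No geometric fiber of $\pi_s$ maps into $\sU$. Otherwise an affine group would act transitively on $\PP^1$ with finite stabilizers. The motive $\pi_s^*\pi_{s!}\sF$ is odd, so Lemma~\ref{lemm:clean} gives $\pi_{s!}\sF=0$. If $ws>w$, then $\Fl_w\cup\Fl_{ws}$ is a $\PP^1$-bundle pulled back from $\pi_s$, and thus $\Gamma_c(\Fl_w\cup\Fl_{ws},b^*\sF)=0$. Induction on the length $l(w)$ gives
\[\Gamma_c(\Fl_w,b^*\sF)\simeq\sA[-l(w)].\]

Hence \eqref{eq:limit} is Tate over $k_0$, and so is its summand $\Psi E(V)$. By Theorem~\ref{theo:Yun}(c), its realization is in degree zero and has unipotent monodromy. Both assertions follow by conservativity on Tate motives.
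\end{proof}

Write the weight-graded object of $\Psi E(V)$ as $\bigoplus_aF_a(V)\otimes\one(a)$, and set $F(V)=\bigoplus_aF_a(V)$. Then $F$ is a monoidal functor to $\Q$-vector spaces. The operator $N$ induces a natural nilpotent endomorphism $e$ of $F$.

\begin{lemm}\label{lemm:regular}
The functor $F$ is symmetric, so that $H=\Aut^\otimes(F)$ is a form of $\hat G$. The endomorphism $e$ lies in $\mathrm{Lie}(H)$, and its centralizer $H_e$ is a unipotent group.
\end{lemm}

\begin{proof}
The realization is exact and faithful on mixed Tate motives. So $F$ is symmetric by Proposition~\ref{prop:R}(b),(c), and $e$ is a tensor derivation because the logarithm of the monodromy is one. Passing to the weight-graded object is exact. Hence the kernel of $e$ on the adjoint representation has the same dimension as the kernel of the realization of $N$. By Theorem~\ref{theo:Yun}(c) this is the rank of $\hat G$. Thus $e$ is a regular nilpotent element. Since $H$ is adjoint, the centralizer of such an element is unipotent.
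\end{proof}

The next statement uses Definition~\ref{defi:transparent}.

\begin{prop}\label{prop:transparent}
If $k$ contains $k_0$, the functor $E_x:\Rep\ra\Chow(k)$ is transparent.
\end{prop}

\begin{proof}
Restrict the operators $R^\pm$ to $X_k\times\{x\}$. Let $\omega$ be the composite of $\Psi$ with the weight complex functor to $K^b(\Chow(k))$. It is symmetric monoidal by \cite{Aoki}, and it sends a constant Chow motive to itself. The complex $\omega E(V)$ has the term $F_a(V)\otimes\one(a)[2a]$ in degree $2a$. It has no odd terms, so its differential is zero. For a Chow motive $C$, we therefore have
\[\End(\omega E(V)\otimes C)=\bigoplus_a\End(F_a(V))\otimes\End(C)\subset\End(F(V))\otimes\End(C).\]

Fix $W$, put $C=E_x(W)$, and let $h_V=\omega(R^+_{V,W})$. By Proposition~\ref{prop:R}(a), the family $(h_V)$ is natural and satisfies $h_\one=1$ and $h_{V\otimes V'}=h_Vh_{V'}$. Its matrix coefficients thus define an algebra homomorphism $\mathcal O(H)\ra\End(C)$. The image $\Lambda_W$ is commutative, and $(h_V)$ is a point $h\in H(\Lambda_W)$. The inverse of $h$ is given by $\omega(R^-)$.

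We claim that $h\in H_e(\Lambda_W)$. By duality, $R^+_{V,W}$ is a morphism from the constant motive $C\otimes C^\vee$ to $E(V\otimes V^\vee)$. Since $N$ is natural and vanishes on constant motives, it annihilates the image of this morphism under $\Psi$. So $h_V$ is annihilated by the action of $e$ on $F(V\otimes V^\vee)=\End(F(V))$. This action is the commutator with $e$, which proves the claim.

Now take data $\alpha,\beta,d_1,\dots,d_r$ as in Definition~\ref{defi:transparent}, and let $D$ be the tensor product of all the auxiliary motives $E_x(W)$. Form the left-hand side of \eqref{eq:closed} over $X_k$, using $E(\alpha)$, $E(\beta)$ and $R^\pm$. We obtain an endomorphism $\tau$ of the constant motive $D$ on $X_k$. By Proposition~\ref{prop:R}(b), its fiber $\tau_x$ is the endomorphism that we must compute. For reasons of weight $\Hom(D,D(-1)[-1])=0$, so $\End_{X_k}(D)=\End(D)$. Thus $\tau$ is constant and $\tau_x=\omega(\tau)$.

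Let $\Lambda$ be the tensor product of the algebras $\Lambda_W$, one for each auxiliary factor. Then $\omega(\tau)$ is the image under $\Lambda\ra\End(D)$ of the value of
\[\varphi(g_1,\dots,g_r)=F(\beta)\circ(g_1\otimes\cdots\otimes g_r)\circ F(\alpha)\]
at a point of $H_e^r(\Lambda)$. The function $\varphi$ on $H^r$ is invariant under simultaneous conjugation. Over $\overline\Q$, the unipotent group $H_e$ is contracted to $1$ by conjugation with a cocharacter. So $\varphi$ is constant on the reduced scheme $H_e^r$, with value $\beta\circ\alpha$. Hence $\tau_x=(\beta\circ\alpha)\Id_D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Extension of the base field is faithful on rational Chow motives. For (1) we may thus assume $k\supset k_0$, and apply Proposition~\ref{prop:transparent} and Theorem~\ref{theo:criterion}.

For (2), let $\mathscr K\subset\Chow(k)$ be the subcategory of finite-dimensional motives, and $\overline{\mathscr K}$ its quotient by numerical equivalence. By the theorem of Andr\'e--Kahn and O'Sullivan \cite{AK,OSullivan}, the projection $\mathscr K\ra\overline{\mathscr K}$ is full and conservative, and it has a symmetric monoidal section $\sigma$. By (1), $E_x$ induces a monoidal functor $\overline E_x:\Rep\ra\overline{\mathscr K}$. It is symmetric, because $E_x(c)-\flip$ is homologically trivial by Proposition~\ref{prop:R}. We take $M_x=\sigma\circ\overline E_x$.
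\end{proof}

\begin{rema}
We have not shown that $E_x$ itself is symmetric. The functor $M_x$ has the same objects up to isomorphism, but its morphisms and constraints are corrected by numerically trivial cycles.
\end{rema}

\section{Application to motivic Galois groups}\label{sec:appl}

Let $\hat{\mathfrak g}$ be the adjoint representation. By Theorem~\ref{theo:main}, the motive $M_x(\hat{\mathfrak g})$ is a Lie algebra in $\Chow(k)$. Every identity between invariant tensors of $\hat G$ holds for it modulo rational equivalence. By \cite{Kimura}, every homologically trivial endomorphism of one of its tensor powers is nilpotent.

\begin{coro}\label{coro:Serre}
Let $k$ be a number field. The following hold for all $x\in X(k)$ outside a thin set.
\begin{enumerate}
\item[(1)] The Galois invariants in the realization of every $M_x(V)$ are spanned by algebraic cycles, over any finite extension of $k$.
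\item[(2)] Modulo homological or numerical equivalence, $M_x$ is an equivalence from $\Rep$ to the pseudo-abelian tensor category generated by $M_x(\hat{\mathfrak g})$. So this motive has motivic Galois group $\hat G$ in the sense of Grothendieck.
\item[(3)] The finite-dimensional motive $M_x(\hat{\mathfrak g})$ does not lie in the tensor category generated by abelian varieties, even over $\overline k$.
\end{enumerate}
\end{coro}

\begin{proof}
By Hilbert irreducibility for $\ell$-adic Lie groups \cite[\S10.6]{SerreMW}, for $x$ outside a thin set the Galois group of $k$ has the same image under $\varrho$ as $\pi_1(X_k)$. This image and its open subgroups are Zariski dense in $\hat G$. So the realization of $M_x(V)$ has no invariants under an open subgroup if $V$ is irreducible and nontrivial. Since $M_x(\one)=\one$, this proves (1).

It also shows that $\Hom(\one,M_x(V))=V^{\hat G}$ modulo either equivalence. Full faithfulness follows by duality. Every irreducible representation is a summand of a tensor power of $\hat{\mathfrak g}$, whence (2). Finally, the $\ell$-adic monodromy group of an abelian variety over a number field has only classical simple factors \cite{Pink}, whence (3).
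\end{proof}

Parts (1) and (2) concern homological equivalence, and could already be deduced from Section~\ref{sec:hecke}. It is their lift to Chow motives that requires Theorem~\ref{theo:main}.

\begin{coro}
For very general $x\in\mathbf C$, every Hodge class of every $M_x(V)$ is algebraic, and the Mumford--Tate group of $M_x(\hat{\mathfrak g})$ is a form of $\hat G$.
\end{coro}

\begin{proof}
The generic fiber of $E(V)$ is a Chow motive. It spreads out over a dense open subset of $X$ and defines there a polarizable variation of Hodge structure, whose $\ell$-adic local system is $V\circ\varrho$. At a very general point, Hodge classes have finite orbits under the monodromy \cite[7.5]{Deligne}. So there is no nonzero one if $V$ is irreducible and nontrivial. As above, all Hodge classes are algebraic, and the Hodge realization of $M_x$ is a fully faithful tensor functor to polarizable Hodge structures.
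\end{proof}

\appendix

\section{A criterion for finite-dimensionality}\label{app:A}

In this appendix $\hat G$ may be any split reductive group over $\Q$. Let $\mathscr C$ be a pseudo-abelian $\Q$-linear symmetric monoidal category, and let $E:\Rep\ra\mathscr C$ be a monoidal functor. Put $R_{V,W}=\flip\circ E(c_{V,W})$. In leg notation,
\[R_{V\otimes V',W}=R_{V,W}R_{V',W},\qquad R_{W,V}=R_{V,W}^{-1}.\]
When $\mathscr C$ is the category of vector spaces, this is the setting of cotriangular Hopf algebras \cite{EG}. The proof of Lemma~\ref{lemm:ideal} below was suggested by Majid's transmutation.

Given a finite sequence $d=((W_1,\epsilon_1),\dots,(W_m,\epsilon_m))$ with $\epsilon_j=\pm1$, set
\[R_V^d=R_{V,W_1}^{\epsilon_1}\cdots R_{V,W_m}^{\epsilon_m}\in\End\bigl(E(V)\otimes E(W_1)\otimes\cdots\otimes E(W_m)\bigr).\]
We call the $E(W_j)$ the auxiliary factors. Different sequences act on different auxiliary factors.

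\begin{defi}\label{defi:transparent}
The functor $E$ is transparent if, for all morphisms $\alpha:\one\ra V_1\otimes\cdots\otimes V_r$ and $\beta:V_1\otimes\cdots\otimes V_r\ra\one$ of $\Rep$ and all sequences $d_1,\dots,d_r$, one has
\begin{equation}\label{eq:closed}
E(\beta)\circ R^{d_1}_{V_1}\cdots R^{d_r}_{V_r}\circ E(\alpha)=(\beta\circ\alpha)\,\Id
\end{equation}
on the tensor product of the auxiliary factors.
\end{defi}

\begin{theo}\label{theo:criterion}
If $E$ is transparent, then $\bigwedge^{\dim U+1}E(U)=0$ for every $U\in\Rep$.
\end{theo}

We use two elementary facts.
\begin{enumerate}
\item[(i)] If $c_\sigma$ permutes the factors of a tensor product, then $E(c_\sigma)$ is $\flip_\sigma$ composed with a product of operators $R$. There is one operator for each pair of factors whose order is reversed.
\item[(ii)] The objects $E(W)$ are dualizable, so strands in a string diagram of $\mathscr C$ may be cut and rejoined. Suppose that a part of a diagram is attached to the rest only through boxes $R^{\pm1}$. Cut the outside strand just before and just after each such box. The part becomes an operator in which each box has its own auxiliary factor, and the value of the diagram depends linearly on this operator. In particular, a part of the form \eqref{eq:closed} may be erased at the cost of the factor $\beta\circ\alpha$.
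\end{enumerate}

Fix $U$, an integer $n\geq1$ and representations $W_1,\dots,W_n$. Call \emph{covariant} a morphism $\hat G^n\ra\End(U)$ that is equivariant for conjugation. For $\underline V=(V_1,\dots,V_n)$, write
\[[\underline V]=V_1^\vee\otimes V_1\otimes\cdots\otimes V_n^\vee\otimes V_n,\]
and let $\ev:[\underline V]\ra\one$ be the product of the evaluations. To a morphism $\kappa:U\ra U\otimes[\underline V]$ of $\Rep$ we attach the covariant
\[f_\kappa(g_1,\dots,g_n)=(\Id\otimes\ev)\circ(g_1,\dots,g_n)\circ\kappa,\]
where $g_i$ acts on the factor $V_i$ only. We also attach to it the operator
\[\langle\kappa\rangle=E(\Id\otimes\ev)\circ R_{V_1,W_1}\cdots R_{V_n,W_n}\circ E(\kappa)\]
on $E(U)\otimes E(W_1)\otimes\cdots\otimes E(W_n)$.

Decompose the $V_i$ into irreducibles. By naturality, only the components of $\kappa$ that match a summand of each $V_i$ with its own dual contribute to $f_\kappa$ and to $\langle\kappa\rangle$. By the Peter--Weyl theorem, $\kappa\mapsto f_\kappa$ identifies the space of covariants with $\bigoplus\Hom(U,U\otimes[\underline V])$, where the sum runs over tuples of irreducibles. So there is a well-defined linear map $f\mapsto\langle f\rangle$ on covariants such that $\langle f_\kappa\rangle=\langle\kappa\rangle$ for every $\kappa$.

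\begin{lemm}\label{lemm:ideal}
Assume that $E$ is transparent. If $f$ is a covariant and $\varphi$ is a conjugation-invariant function on $\hat G^n$, then $\langle\varphi f\rangle=\varphi(1,\dots,1)\langle f\rangle$.
\end{lemm}

\begin{proof}
Write $f=f_\kappa$. In the same way, represent $\varphi$ by a morphism $\alpha:\one\ra[\underline Y]$, so that $\varphi(1,\dots,1)=\ev\circ\alpha$. Then $\varphi f$ is represented by
\[c_\sigma\circ(\kappa\otimes\alpha):U\ra U\otimes\bigotimes_{i=1}^n\bigl(Y_i^\vee\otimes V_i^\vee\otimes V_i\otimes Y_i\bigr).\]
Here $\sigma$ is a shuffle: it preserves the order of the outputs of $\kappa$ and the order of those of $\alpha$. By (i), $E(c_\sigma)$ is $\flip_\sigma$ composed with boxes $R^{\pm1}$, each of which joins an output of $E(\alpha)$ to an output of $E(\kappa)$. Moreover $R_{V_i\otimes Y_i,W_i}=R_{V_i,W_i}R_{Y_i,W_i}$, and the evaluation of $V_i\otimes Y_i$ is that of $V_i$ followed by that of $Y_i$.

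In the diagram of $\langle\varphi f\rangle$, the strands $E(Y_i^\vee)$ and $E(Y_i)$ therefore form a part of the form \eqref{eq:closed}, with $\beta=\ev$. Erasing it leaves the diagram of $\langle f\rangle$. We conclude by (ii).
\end{proof}

\begin{lemm}\label{lemm:nil}
If $E$ is transparent and $n\geq2^{\dim U}$, then
\[(R_{U,W_1}-1)\cdots(R_{U,W_n}-1)=0.\]
\end{lemm}

\begin{proof}
Let $f(g)=(g_1-1)\cdots(g_n-1)\in\End(U)$. We first check that the left-hand side is $\langle f\rangle$. Take all $V_i=U$, and $\kappa=\mathrm{coev}^{\otimes n}\otimes\Id_U$ with $\mathrm{coev}:\one\ra U\otimes U^\vee$. Then $f_\kappa=g_1\cdots g_n$. The triangle identities, which $E$ preserves, give $\langle\kappa\rangle=R_{U,W_1}\cdots R_{U,W_n}$. The same holds for a subproduct, on taking $V_i=\one$ at the omitted indices. Expanding $f$ gives the assertion.

Let $\mathfrak a\subset\mathcal O(\hat G^n)$ be the ideal generated by the invariant functions that vanish at $(1,\dots,1)$. Consider the non-unital $\Q$-subalgebra of $\End(U)\otimes\mathcal O(\hat G^n)/\mathfrak a$ generated by the $g_i-1$. All its elements have trace zero. By Newton's formulas and the Cayley--Hamilton theorem, each element $a$ satisfies $a^{\dim U}=0$. By the Nagata--Higman theorem \cite{Higman}, every product of $2^{\dim U}$ elements vanishes. So the entries of $f$ lie in $\mathfrak a$. As $\hat G$ is reductive, $f=\sum\varphi_jf_j$, where the $f_j$ are covariants and the $\varphi_j$ are invariants vanishing at $(1,\dots,1)$. Lemma~\ref{lemm:ideal} gives $\langle f\rangle=0$.
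\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:criterion}]
Put $m=\dim U+1$ and $n=2^{\dim U}$. For $i\neq j$, let $\nu_{ij}\in\End(E(U)^{\otimes m})$ be $R_{U,U}-1$ acting on the factors $i$ and $j$, in this order.

Consider a product of such operators in which the index $i$ occurs at least $n$ times, always in the first position. Apply (ii) to the $i$th strand: Lemma~\ref{lemm:nil} shows that the product is zero. In particular $\nu_{ij}$ is nilpotent. So $\nu_{ji}=(1+\nu_{ij})^{-1}-1$ is a polynomial in $\nu_{ij}$ without constant term, and the condition on the position of $i$ can be dropped. Hence every product of $mn$ operators $\nu_{ij}$ vanishes.

Let $\mathfrak n$ be the span of the operators $\flip_\sigma\circ\nu$, where $\nu$ is a nonempty product of the $\nu_{ij}$. Conjugation by $\flip_\sigma$ permutes the $\nu_{ij}$, so $\mathfrak n$ is a nilpotent algebra. Since $\bigwedge^mU=0$, we have $\sum_\sigma\mathrm{sgn}(\sigma)E(c_\sigma)=0$. By (i), $E(c_\sigma)-\flip_\sigma$ lies in $\mathfrak n$. So the idempotent $\frac1{m!}\sum_\sigma\mathrm{sgn}(\sigma)\flip_\sigma$ lies in $\mathfrak n$, and is zero.
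\end{proof}

\section{Nearby motives on the affine flag variety}\label{app:B}

We keep the notation of the proof of Proposition~\ref{prop:Tate}. The use of hyperbolic localization to study $\Psi(\IC_V)$ goes back to Haines and Richarz \cite{HR}. For unipotent nearby motives, the Tate property is proved by Cass, van den Hove and Scholbach \cite{CHS}. We include an argument for the full functor $\Psi$.

Let $Z$ be projective over the curve $X\cup\{1\}$, with a fiberwise $\Gm$-action and a linearized relatively ample line bundle. Let $Z^0$ be the fixed locus and $Z^+$ the attractor, with its morphisms $\pi:Z^+\ra Z^0$ and $\iota:Z^+\ra Z$. For an equivariant motive $A$ on $Z|_X$, the integral identity is the isomorphism
\begin{equation}\label{eq:II}
\pi_!\iota^*\Psi(A)\simeq\Psi(\pi_!\iota^*A).
\end{equation}
It is local on $Z^0$, and invariant affine open subsets of $Z$ embed in vector bundles with a linear action. So it reduces to \cite[Theorem 3.1]{Ivorra}, whose proof applies to \'etale motives. The general statement is in \cite{Pham}.

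Fix a maximal torus in the Borel subgroup given by $u$ at $1$, and let $\Gm$ act on $\mathscr G$ through a regular cocharacter of this torus. Let $Y$ be $\Gr$ or $\Fl$. Each Iwahori orbit $Y_v$ is an affine space with a linear action and a single fixed point $v$. Let $S_w\subset Y$ be the attractor of a fixed point $w$.

\begin{lemm}\label{lemm:BB}
The motive $\Gamma_c(S_w\cap Y_v,\one)$ is Tate. The intersection is empty unless $w\leq v$, and it is an affine space if $w=v$.
\end{lemm}

\begin{proof}
The second sentence is clear. Let $\tilde Y\ra\overline{Y_v}$ be a Bott--Samelson resolution. The complement of $Y_v$ in $\tilde Y$ is an invariant simple normal crossing divisor. Every intersection of its components, including $\tilde Y$ itself, is smooth and projective with finitely many fixed points. In each of them the preimage of $S_w$ is a union of Bia\l ynicki-Birula cells, which are affine spaces. The result follows by localization.
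\end{proof}

\begin{prop}\label{prop:central}
The restriction of $\Psi(\IC_V)$ to each orbit $\Fl_w$ is a constant Tate motive.
\end{prop}

\begin{proof}
Let $Z\subset\mathscr G$ be the closure of the support of $\IC_V$. The group scheme of positive loops acts on $Z$ through a smooth quotient, and its fiber at $1$ is the Iwahori group. Since $\Psi$ commutes with smooth pullback, the pullbacks of $\Psi(\IC_V)$ by the action and by the projection are isomorphic. The orbit map onto $\Fl_w$ has a section. So the restriction of $\Psi(\IC_V)$ to $\Fl_w$ is constant; call its fiber $\Psi_w$.

Over $X$, the reduced fixed locus of $Z$ is a finite disjoint union of copies of $X$, indexed by fixed points $v$ of $\Gr$. On each copy, $\pi_!\iota^*\IC_V$ is constant with fiber $\Gamma_c(S_v,\IC_V)$, which is Tate by Lemma~\ref{lemm:BB}. Each copy extends to a section over $X\cup\{1\}$, and $\Psi$ commutes with finite direct images. So the stalks of the right-hand side of \eqref{eq:II} are Tate. In other words, $\Gamma_c(S_w,\Psi(\IC_V))$ is Tate for every fixed point $w$ of $\Fl$.

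This motive is a successive extension of the $\Psi_v\otimes\Gamma_c(S_w\cap\Fl_v,\one)$ for $v\geq w$. The term $v=w$ is a twist and shift of $\Psi_w$. Only finitely many $\Psi_v$ are nonzero, so descending induction on $w$ and Lemma~\ref{lemm:BB} show that every $\Psi_w$ is Tate.
\end{proof}

\end{document}
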